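\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Df}{\mathrm{Diff}^1_\omega(M)}
\newcommand{\Of}{\mathcal{O}}
\newcommand{\Ef}{\mathcal{E}}
\newcommand{\Qf}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\begin{document}

\title[Generic shadowing for area-preserving diffeomorphisms]{On the genericity of the shadowing property for area-preserving $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^1$-generic area-preserving diffeomorphism of a closed surface has the shadowing property. This settles a conjecture of Bessa, Lee and Wen. It carries the theorem of Guihéneuf and Lefeuvre on conservative homeomorphisms over to the $C^1$ topology on surfaces; in higher dimensions the corresponding statement is false. As a consequence, the specification property is also $C^1$-generic, and on the torus the generic rotation set is a rational polygon.
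\end{abstract}

\maketitle

\section{Introduction}

A computer does not produce an orbit of a dynamical system, but only a sequence which is an orbit up to small errors. The shadowing property guarantees that such a sequence stays close to a true orbit for all time. Guihéneuf and Lefeuvre \cite{GL} showed that generic conservative homeomorphisms have this property. They also observed that these homeomorphisms are nowhere differentiable, and presented their theorem as a first step towards the $C^r$ topologies. For diffeomorphisms the known results point the other way: generically, shadowing tends to force uniform hyperbolicity. We show that area-preserving maps of surfaces are an exception. In the $C^1$ sense most of them have the shadowing property, whether they are hyperbolic or not.

\subsection{General set-up}

Let $M$ be a closed connected surface with a smooth area form $\omega$ and a Riemannian metric inducing this area. We write $\Df$ for the space of $C^1$ diffeomorphisms preserving $\omega$, with the $C^1$ topology. It is a Baire space, and a property is \emph{generic} if it holds on a countable intersection of dense open sets. All maps of $M$ below preserve $\omega$, and ``smooth'' means $C^\infty$.

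\subsection{The shadowing property}

\begin{definition}
A \emph{$\delta$-pseudo orbit} of $f$ is a sequence $(x_n)$ such that $\dist(f(x_n),x_{n+1})\le\delta$ for all $n$. It is \emph{$\eps$-shadowed} if some point $x$ satisfies $\dist(f^n(x),x_n)\le\eps$ for all $n$. The map $f$ has the \emph{shadowing property} if for every $\eps>0$ there is $\delta>0$ such that all $\delta$-pseudo orbits $(x_n)_{n\in\Z}$ are $\eps$-shadowed.
\end{definition}

By compactness it is enough to shadow finite pseudo orbits. We denote by $A_\eps$ the set of $f\in\Df$ for which there are $\delta>0$ and a neighbourhood of $f$ in which every $\delta$-pseudo orbit of every map is $\eps$-shadowed. This set is open.

\subsection{Main result}

\begin{theorem}\label{th:main}
For every $\eps>0$ the set $A_\eps$ is dense. In particular, the shadowing property is generic in $\Df$.
\end{theorem}

Shadowing is generic among homeomorphisms, by Pilyugin and Plamenevskaya \cite{PP} in the dissipative case and by \cite{GL} in the conservative case. It is not $C^1$-generic in dimension three \cite{BDT}, and Abdenur and Díaz \cite{AD} conjectured that a generic dissipative diffeomorphism with shadowing is hyperbolic. In the conservative setting, Bessa \cite{B} proved that $C^1$-robust shadowing characterizes Anosov maps. Bessa, Lee and Wen \cite{BLW} proved that, in dimension at least three, a $C^1$-generic volume-preserving diffeomorphism has shadowing, or weak specification, only if it is Anosov.

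They left the case of surfaces open, and related it to Smale's problem on the $C^1$-density of hyperbolicity. In view of a theorem of Moreira \cite{M}, they conjectured that the non-Anosov area-preserving maps without shadowing, or without weak specification, form a meagre set \cite[\S3.1]{BLW}. Theorem \ref{th:main} and the corollary below prove both statements. Recall that a generic non-Anosov element of $\Df$ has dense elliptic periodic points \cite{N} and zero Lyapunov exponents almost everywhere \cite{Bo}. The shadowing we obtain therefore coexists with a strong lack of hyperbolicity.

Let us draw some consequences. Since area is preserved, every point is chain recurrent. As $M$ is connected, any two points can then be joined by $\delta$-pseudo orbits of every large length \cite{RW}. With shadowing, this gives topological mixing and the (non-periodic) specification property. Mixing and shadowing imply the average and asymptotic average shadowing properties \cite[Theorem 3.8]{KKO}.

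Suppose now that $M$ is the torus and $f$ is homotopic to the identity. Cut $M$ into small squares, join two squares when the image of the first meets the second, and label this edge by the integer displacement of a lift. Orbits give paths in this graph, and paths give pseudo orbits, which are shadowed. So the rotation set of $f$ is that of a finite strongly connected graph, namely the convex hull of the means of its simple cycles. For generic homeomorphisms this was known from \cite{Pa,GK}. We obtain:

\begin{corollary}
A generic element of $\Df$ has the specification, average shadowing and asymptotic average shadowing properties. If $M$ is the torus and this element is homotopic to the identity, its rotation set is the convex hull of finitely many rational points.
\end{corollary}

\subsection{Reading guide}

The perturbations of \cite{GL} are large in the $C^1$ topology, and we follow another route.
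\begin{enumerate}
\item We approximate $f$, in the Lipschitz sense, by a piecewise smooth homeomorphism which is uniformly hyperbolic, like a Lozi map. Its unstable curves fold along finitely many arcs, the \emph{walls}. Elliptic orbits of small period become singularities with prongs.
\item Some periodic orbits, the \emph{gates}, have small homoclinic loops on all sides. At a gate, any past can be connected to any future. We show that every unstable curve reaches a gate.
\item A further perturbation forces every orbit which meets a wall to pass close to a gate. After smoothing, the orbits which stay away from the gates form a hyperbolic set.
\item A pseudo orbit is then shadowed by hyperbolicity between its passages near the gates, and the pieces are glued at the gates.
\end{enumerate}

Several ideas are borrowed. Our towers are a variant of those of Bonatti and Crovisier \cite{BC}, and the creation of large derivatives by a conjugacy comes from \cite{BCW}. Step 1 also uses a simple form of Gromov's convex integration and of the avalanche principle of Goldstein and Schlag. Lemma \ref{lem:cut} is modelled on the growth lemmas for billiards, and our use of continua follows Kato \cite{K}. The role of turning points in shadowing goes back to \cite{CKY}, and small horseshoes are used to obtain shadowing near a rotation in \cite{KP}. Finally, the principle that $C^1$ distortion accumulated over many iterates can separate two Cantor sets is due to Moreira \cite{M}. We do not use his theorem, but Step 3 is a conservative counterpart of it.

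Section 2 collects the tools, Section 3 contains the proof, and Section 4 a few remarks.

\section{Toolbox}

We fix $\eps>0$. All the maps of $M$ that we construct are close to a given diffeomorphism in the Lipschitz sense, and $\Lambda\ge10$ is a Lipschitz constant for them and their inverses. The letters $C$ and $c$ denote large and small positive constants.

\subsection{Piecewise hyperbolic maps}

A periodic orbit of period $q$ of a homeomorphism $G$ is a \emph{prong orbit} if $G$ is smooth near all its points except one, $p$, and if $G^q=R\circ\Phi$ in polar Darboux coordinates $(r,\vartheta)$ at $p$. Here $R$ is a rotation by a multiple of $2\pi/Q$ for some integer $Q$, and $\Phi$ is the time-one map of the Hamiltonian $\nu r^2\sin(2Q\vartheta)$, with $\nu>0$.

The branched cover $(r,\vartheta)\mapsto(r/\sqrt Q,Q\vartheta)$ sends $\Phi$ to a linear hyperbolic map, and $R$ is a deck transformation. So $p$ has $2Q$ stable and $2Q$ unstable separatrices. They alternate and bound $4Q$ sectors, on which $G^q$ is linear in bi-Lipschitz coordinates. If each point of the orbit is blown up into a circle of directions, $G$ and $DG$ extend continuously.

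\begin{definition}
A bi-Lipschitz homeomorphism $G$ is \emph{piecewise smooth} if there are a finite union $\Sigma$ of prong orbits and a union $\Gamma\subset M\setminus\Sigma$ of smooth compact arcs $\Gamma_1,\dots,\Gamma_k$, the \emph{walls}, such that:
\begin{itemize}
\item $G$ is smooth outside $\Gamma\cup\Sigma$, and its restriction to each wall, slightly prolonged, is smooth;
\item a neighbourhood of $\Gamma$ is covered by finitely many \emph{pieces}, which are closures of open sets, and on each piece $G$ coincides with a smooth map defined near it, called a \emph{branch}.
\end{itemize}
\end{definition}

Walls may cross or overlap. A branch is \emph{active} at $x\in\Gamma$ if its piece contains $x$. Outside $\Gamma$ the only active branch is $G$ itself. An orbit is \emph{clean} if it avoids $\Gamma$. A \emph{cocycle} along an orbit $(x_n)$ is a sequence $(A_n)$, where $A_n$ is the derivative at $x_n$ of any active branch. Its \emph{solutions} are the sequences of vectors with $w_{n+1}=A_nw_n$.

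\begin{definition}
The map $G$ is \emph{piecewise hyperbolic} if:
\begin{itemize}
\item[(H)] there are $C$ and $\lambda>1$ such that every cocycle has an invariant splitting $E^s\oplus E^u$ with angle at least $1/C$, where $n$ forward steps contract $E^s$, and $n$ backward steps contract $E^u$, by $C\lambda^{-2n}$;
\item[(T)] no wall is tangent to $E^s$ or to $E^u$, for any cocycle.
\end{itemize}
\end{definition}

After blowing up $\Sigma$, the cocycles form a compact set. A continuous $\mathrm{SL}(2,\R)$ cocycle over a homeomorphism of a compact space is uniformly hyperbolic if and only if it has no nonzero bounded solution (see \cite{Zh}). So (H) is equivalent to the absence of such solutions. Conditions (H) and (T) persist, with uniform constants and the same walls, for $\varphi\circ G$, where $\varphi$ is a \emph{small perturbation}. By this we mean a smooth diffeomorphism which is $C^1$-close to the identity and equal to it on a fixed neighbourhood of $\Sigma$.

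\subsection{Gates}

Two arcs \emph{cross} if there is a square in a chart such that the first arc lies in the open horizontal strip spanned by the square and has points on both sides of it, and the second does the same vertically. Any two continua with these properties meet. Transverse curves contain subarcs which cross.

Consider a prong orbit, or a saddle with a clean orbit. A \emph{local} unstable (resp.\ stable) separatrix at one of its points is an initial segment of a separatrix whose backward (resp.\ forward) iterates have diameter less than $\eps$.

\begin{definition}
Such an orbit is a \emph{gate} if there are a choice of local separatrices and an integer $n$ with the following property. For every point $p$ of the orbit, every local unstable separatrix $U$ at $p$ and every local stable separatrix $S$ at $G^n(p)$, there is an arc $\alpha\subset U$ such that $G^n(\alpha)$ crosses a subarc of $S$, and $\dist(G^j(z),G^j(p))<\eps$ for $z\in\alpha$ and $0\le j\le n$.
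\end{definition}

By increasing $n$, the local separatrices can be taken as short as we wish. Hence a gate remains a gate under $C^0$-small perturbations which leave the map unchanged on a fixed neighbourhood of it.

\subsection{Perturbation lemmas in topology $C^1$}

\begin{lemma}[Kicks]\label{lem:kick}
In Darboux coordinates $(x,y)$, let $v=\partial_y$ and $\Pi w=\omega(v,w)v$. Let $\chi$ be a smooth function with compact support and values in $[0,1]$, and let $a>0$ be small. For every small $\rho>0$ there is a piecewise smooth map, called a \emph{kick}, which is supported in the support of $\chi$ and such that:
\begin{enumerate}
\item it is $O(\rho)$-close to the identity, and its walls are tangent to $v$ up to $O(\rho)$ and lie in any given neighbourhood of the support;
\item up to $O(\rho)$, the derivative of each active branch is $I+a\Pi$, $I-a\Pi$ or $I$, and $I$ does not occur in the \emph{plateau}, the interior of $\{\chi=1\}$;
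\item it is a limit, uniformly and in $C^1$ away from the walls, of smooth diffeomorphisms which are $O(a+\rho)$-close to the identity in $C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be the $C^1$ function supported in $[0,1]$ with $b''=-1$ on $(\frac14,\frac34)$ and $b''=1$ on the rest of $(0,1)$. The function $h(u,t)=t^2b(u/t)$ is $C^1$ and piecewise quadratic on $\{t\ge0\}$. Set
\[H(x,Y)=a\rho^2\sum_{n\in\Z}h\big(x/\rho-n,\chi(x,Y)\big),\]
and define $(x,y)\mapsto(X,Y)$ by $X=x+\partial_YH$ and $y=Y+\partial_xH$. The walls lie on the curves $x=\rho(n+t\chi(x,Y))$ with $t\in\{0,\frac14,\frac34,1\}$, along each of which $dH$ is smooth. Between them $H$ is smooth, $\partial_x^2H$ is $\pm a$ or $0$ up to $O(\rho)$, and the other second derivatives are $O(\rho)$. The value $0$ does not occur in the plateau. For (3), mollify $H$.
\end{proof}

\begin{lemma}[Prongs]\label{lem:prong}
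Let $p$ be an elliptic periodic point, with irrational rotation number, of a smooth map $f$, and let $N_0\ge1$. By a perturbation which is supported near $p$, smooth outside $p$ and arbitrarily small in the Lipschitz sense, the orbit of $p$ can be turned into a prong orbit which is a gate, without creating periodic points of period at most $N_0$.
\end{lemma}

\begin{proof}
Let $q$ be the period. Cutting off a generating function, we make $f^q$ a rotation near $p$. On a smaller disc we change its angle to a nearby multiple of $2\pi/Q$. We then compose with the time-one map of
\[H=\nu r^2\big(\sin(2Q\vartheta)-b(r)\big).\]
Here $b$ vanishes near $0$ and then increases, with positive derivative, beyond $1$. The function $H$ is cut off further away, and $\nu$ is very small. Its zero level consists of $2Q$ loops, each joining an unstable separatrix to an adjacent stable one. Small perturbations along the loops make each of these pairs intersect transversally.

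The iterates of an arc transverse to a stable separatrix accumulate on both adjacent unstable separatrices, in the frame rotating with $R$. They therefore cross the next stable separatrix as well. Going round $p$, we find that every unstable separatrix crosses every stable one after any large number of iterates, within the small disc. So the orbit is a gate. The return map stays Lipschitz-close to an irrational rotation, so it has no new periodic points of bounded period.
\end{proof}

Cutting off $H$ on a tiny disc around $p$ smooths the singularity and keeps the perturbation small in $C^1$.

\subsection{Towers}

An open set $V$ is an \emph{isolating block} if each point of $\partial V$ has its image or its preimage outside $\overline V$.

\begin{lemma}\label{lem:tower}
Let $f$ be smooth outside the set $P$ of its periodic points of period at most $1000N$. Assume that $P$ is finite, and let $V\supset P$ be an isolating block. There are open sets $U'\Subset U$ such that:
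\begin{enumerate}
\item the sets $f^n(\overline U)$, $0\le n\le N$, are pairwise disjoint and avoid $P$;
\item every $x\notin V$ has an iterate $f^n(x)\in U'$ with $|n|\le10N$;
\item every $x\in\overline U$ has an iterate $f^n(x)\notin V$ with $|n|\le4N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M\setminus V$ by finitely many closed discs $D$, each disjoint from its first $10N$ iterates. We enlarge $U$ once for each disc, keeping (1) and (3). After a slight enlargement, $\partial U$ is smooth and, by transversality, no orbit meets it three times in $20N+1$ consecutive steps.

Let $Z$ be the compact set of points $x\in D\setminus V$ with $f^n(x)\notin U$ for $|n|\le10N$. The orbit of such a point meets $\overline U$ at most twice in this time range. So for some $i\in\{-1,0,1\}$ it avoids $\overline U$ during $[3Ni-N,3Ni+N]$. This condition is open, and we can write $Z=Z_{-1}\cup Z_0\cup Z_1$ accordingly, with $Z_i$ compact. Add to $U$ small neighbourhoods of the sets $f^{3Ni}(Z_i)$.

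Property (1) is preserved. So is (3), because a point of $V$ close to $\partial V$ has its image or its preimage outside $V$. At the end (2) holds for $U$, hence for a slightly smaller set $U'$.
\end{proof}

\subsection{Unstable curves}

\begin{definition}
A piecewise hyperbolic map $G$ is in \emph{general position} if:
\begin{itemize}
\item[(G1)] there are $m$ and $C_0$ such that, for every neighbourhood $W$ of $\Sigma$ and all large $L$, an orbit segment of length at most $L$ lying outside $W$ is within $\Lambda^{-C_0L}$ of $\Gamma$ at no more than $m$ times;
\item[(G2)] for $n\ge1$, the images of the walls under $G^n$ are transverse to the walls, whichever active branches are used.
\end{itemize}
\end{definition}

In particular every orbit meets $\Gamma$ at most $m$ times.

Fix such a map and an open neighbourhood $W$ of $\Sigma$. Let $\Ef^u$ be the set of unit vectors which span $E^u$ for some cocycle. It is closed away from $\Sigma$. By (H), (T) and compactness there is $\theta>0$ with the following property. Along an orbit segment outside $W$, and for any cocycle, a vector $\theta$-close to $\Ef^u$ is expanded like the norm of the cocycle, up to a factor $C$. Its iterates make an angle at least $1/C$ with the walls and with $E^s$, and their angle with $E^u$ decreases exponentially.

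An \emph{unstable curve} is a nontrivial Lipschitz arc whose oriented tangent vectors are all, in a chart, $\theta$-close to a single vector of $\Ef^u$, in base point and in direction. \emph{Stable curves} are defined symmetrically, and what follows also holds for them and $G^{-1}$.

\begin{lemma}[Cutting]\label{lem:cut}
There is $C$ such that for every large $T$ there are $r_T,c_T>0$ with the following property. Let $F=\varphi\circ G$, where the perturbation $\varphi$ is small enough in terms of $T$. Let $\alpha$ be an unstable curve of length $\ell\le r_T$ such that $F^j(\alpha)$ avoids $W$ for $0\le j\le T$. Then $\alpha$ has a subarc $\alpha'$, at distance at least $c_T\ell$ from its ends, such that:
\begin{enumerate}
\item $\dist(F^j(\alpha'),\Gamma)\ge c_T\ell$ for $0\le j<T$;
\item $F^T(\alpha')$ is an unstable curve of length at least $\ell\,\|DF^T(z)\|/C\ge\lambda^T\ell$, for every $z$ within $c_T\Lambda^{-T}\ell/2$ of $\alpha'$.
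\end{enumerate}
\end{lemma}

\begin{proof}
By (G1) there is $d>0$, depending on $T$, such that if $r_T$ and $\varphi$ are small, the first $T$ iterates of $\alpha$ come within $d$ of $\Gamma$ at no more than $m$ times. Start with the middle third of $\alpha$. At each of these times the current arc is uniformly transverse to the $k$ walls, so it meets each of them at most once. It therefore has a subarc of relative length at least $1/(4k)$ whose distance to $\Gamma$ is at least a fixed multiple of its length. We keep this subarc.

Along the arcs that we keep, the derivative of each iterate is nearly constant, and it expands all tangent vectors like its norm, up to a factor $C$. So each of the $m$ cuts costs a factor independent of $T$. The last image is an unstable curve because directions converge to $E^u$.
\end{proof}

\section{Proof of main theorem}

Theorem \ref{th:main} follows from five lemmas.

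\begin{lemma}\label{lem:approx}
Let $f$ be smooth. Assume that its periodic points are hyperbolic, or elliptic with irrational rotation number, and that one of them is elliptic. For every neighbourhood $\mathcal U$ of $f$ in $\Df$ there is a piecewise hyperbolic map $G$ such that:
\begin{itemize}
\item $\Sigma$ is nonempty and consists of gates;
\item $G$ is a limit of smooth elements of $\mathcal U$, uniformly on $M$ and in $C^1$ on compact subsets of $M\setminus(\Gamma\cup\Sigma)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:gp}
A piecewise hyperbolic map can be put in general position by an arbitrarily small perturbation.
\end{lemma}

In the next three lemmas, $G$ is piecewise hyperbolic and in general position, and $\Sigma\neq\emptyset$.

\begin{lemma}\label{lem:shadow}
One can assign to every gate of $G$ an open neighbourhood, its \emph{core}, so that the following holds. Let $\Of$ be the union of the cores of finitely many gates. If $g$ is smooth and $C^0$-close enough to $G$, and its maximal invariant set in $M\setminus\Of$ is hyperbolic, then $g\in A_{4\eps}$.
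\end{lemma}

\begin{lemma}\label{lem:gates}
For every open neighbourhood $W$ of $\Sigma$ there are finitely many gates such that each unstable curve contains a point whose forward orbit meets $W$ or converges to one of these gates. The same holds for stable curves and backward orbits.
\end{lemma}

\begin{lemma}\label{lem:slide}
Let $\Of$ be an open set containing $\overline W$. Assume that each unstable curve contains a point whose forward orbit meets $\Of$, and each stable curve a point whose backward orbit meets $\Of$. Then there are arbitrarily small perturbations $\varphi$ such that every orbit of $\varphi\circ G$ which meets $\Gamma$ also meets $\Of$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
We show that every nonempty open set of $\Df$ meets $A_{4\eps}$. If it contains an Anosov map, this is the shadowing lemma. Otherwise it contains a map with an elliptic periodic point, by Newhouse's dichotomy \cite{N}. Smooth maps are dense in $\Df$ \cite{Z}, and the periodic points of a generic smooth map are hyperbolic, or elliptic with irrational rotation number \cite{R}. So the open set contains a map $f$ as in Lemma \ref{lem:approx}.

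Apply Lemmas \ref{lem:approx} and \ref{lem:gp} to get $G$, whose prong orbits are gates. Choose $W$ relatively compact in the union of their cores. Let $\Of$ be the union of these cores and of the cores of the gates given by Lemma \ref{lem:gates}, and take $\varphi$ from Lemma \ref{lem:slide}. The maximal invariant set $X$ of $\varphi\circ G$ in $M\setminus\Of$ is compact and avoids $\Gamma\cup\Sigma$. By (H) it is a hyperbolic set.

Let $g$ be a smooth approximation of $\varphi\circ G$ given by Lemma \ref{lem:approx}. It lies in our open set if all the perturbations are small. Its maximal invariant set in $M\setminus\Of$ lies close to $X$, where $g$ is $C^1$-close to $\varphi\circ G$. So this set is hyperbolic, and $g\in A_{4\eps}$ by Lemma \ref{lem:shadow}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Fix a small $\eta>0$. All perturbations will have Lipschitz size $O(\eta)$. In this proof $C$ and $c$ depend only on $M$ and $\Lambda$. We will choose $K$ large in terms of $\eta$, then $N$, then $\ell$. We take $N$ larger than the period of some elliptic point.

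\step{Step 1: prongs and tower}
By Lemma \ref{lem:prong}, turn the elliptic orbits of period at most $1000N$ into prong gates, and keep the name $f$. The set $P$ of points of period at most $1000N$ is finite. Let $V\supset P$ be a small isolating block, made of boxes in adapted coordinates. Orbit segments in $V$ are uniformly hyperbolic. If $V$ is small, any other periodic orbit which enters $V$ spends $1000N$ consecutive steps outside $V$ before leaving a fixed isolating neighbourhood of $P$.

Take $U'\Subset U$ from Lemma \ref{lem:tower}. The \emph{tower} is the union of the \emph{levels} $f^n(\overline U)$, $0\le n\le N$, and a \emph{visit} is a time at which an orbit is in $U'$. Then:
\begin{itemize}
\item[(a)] at a time more than $15N$ away from every visit, the orbit is in $V$ and outside the tower;
\item[(b)] a periodic orbit outside $P$ has more than five visits per period.
\end{itemize}

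\step{Step 2: large derivatives}
We conjugate $f$ inside the tower so that each $x\in\overline{U'}$ has two levels $n_1<n_2$ in $[N/10,9N/10]$ with
\begin{equation}\label{eq:growth}
\|Df^{n_2-n_1}(f^{n_1}(x))\|\ge K.
\end{equation}
Choose three disjoint blocks of $N'=\lfloor N/5\rfloor$ steps in this range, starting at levels $m_1,m_2,m_3$. Let
\[\phi_j(x)=\max_{0\le n\le N'}\|Df^n(f^{m_j}(x))\|.\]
The map $(\phi_1,\phi_2,\phi_3)$ is Lipschitz on the surface $\overline U$, so it misses some point $(K_1,K_2,K_3)\in[K,2K]^3$. Hence there is $\tau>0$ such that every $x$ satisfies $|\phi_j(x)-K_j|>\tau$ for some $j$.

On the level $m_j$, take a smooth function $\chi$ supported in the image of $U\cap\{\phi_j<K_j\}$ and equal to $1$ on the image of $\overline{U'}\cap\{\phi_j\le K_j-\tau\}$. Fix functions $u_1,\dots,u_d$ on $M$ such that $\max_i|du_i|\ge1$ everywhere. Consider the $2d$ Hamiltonians
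\[\rho^2\chi\cos(u_i/\rho),\qquad\rho^2\chi\sin(u_i/\rho).\]
In bounded time their flows change $u_i$ by $O(\rho^2)$. So their derivatives at time $t$ are, up to $O(\rho)$, shears of strength $t\chi|du_i|^2|\cos(u_i/\rho)|$ or $t\chi|du_i|^2|\sin(u_i/\rho)|$. At each point where $\chi=1$, one of them has norm at least $2K^2$ at time $10K^2$.

Let $\Psi_0=\mathrm{id},\Psi_1,\dots,\Psi_{N'}=\mathrm{id}$ run each of these flows in turn up to time $10K^2$ and back, in time steps at most $\eta/K^2$. This is possible when $N$ is large. Conjugate $f$ by the map equal to $f^n\Psi_nf^{-n}$ on the level $m_j+n$. Since $\|Df^n\|\le2K$ on the support of $\chi$, the perturbation has $C^1$ size $O(\eta)$.

If $\phi_j(x)>K_j+\tau$, nothing changes for $x$ in the $j$-th block, and \eqref{eq:growth} holds. If $\phi_j(x)<K_j-\tau$, it holds because $\|Df^nD\Psi_n\|\ge2K^2/2K$ for some $n$. Properties (a) and (b) are unaffected, and the gates persist for small $\rho$. We keep the name $f$.

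\step{Step 3: slots}
Cover $\overline{U'}$ by the interiors of small closed discs $D\subset U$. Colour them with at most $C$ colours, so that discs of the same colour are disjoint. On each disc, \eqref{eq:growth} holds with $K/2$ for fixed $n_1,n_2$.

Assign to $D$ a \emph{group} of four levels near $n_1$ and a group of four levels near $n_2$. We use distinct residues, modulo a constant, for distinct colours and for each of the eight choices. The corresponding images of the discs, called \emph{slots}, are then pairwise disjoint. The derivative from a slot of the first group of $D$ to a slot of the second has norm at least $K/C$.

Let $\ell\gg N$. A time is \emph{marked} for an orbit if it is at distance $0$, $\ell$ or $2\ell$ from a time spent in a slot, with at most one visit in between. An interval of time is \emph{admissible} if its ends are marked, its length is at most $10\ell$, and it contains at most five visits. By (a), and since passages through $\overline U$ are more than $N$ apart, the admissible intervals containing a given time contain at most $C$ marked times in all. By (b) and compactness, if the discs are small, no slot is met twice during an admissible interval.

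\step{Step 4: choice of the kicks}
We treat the groups one after another. For a group attached to $D$, cover a slightly smaller disc by a fine lattice of slightly overlapping closed squares, in four colours, so that squares of the same colour are disjoint. Push the squares of the $i$-th colour to the $i$-th slot of the group, and call their images \emph{patches}. Each patch will carry a kick, with its own direction $v$ and amplitude $a\le\eta$. We choose the functions $\chi$ so that the plateaus, pulled back to $D$, cover the smaller disc, and the smaller discs still cover $\overline{U'}$.

When an orbit is in a patch, we may insert one of four matrices in the product of the derivatives of $f$. The \emph{passive} state is $I$. The \emph{effective} states are $I+a\Pi$, $I-a\Pi$ and $\Pi$. We claim that directions and amplitudes can be chosen so that, for every orbit, every admissible interval and every choice of states, the resulting product $A$ satisfies
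\begin{equation}\label{eq:prod}
\mu\prod_i\|B_i\|\le\|A\|\le\mu^{-1}\prod_i\|B_i\|.
\end{equation}
Here the $B_i$ are the derivatives of $f$ along the subintervals cut out by the effective states, and $\mu>0$ depends on $\eta$ but not on $K$, $N$ or $\ell$.

The upper bound is clear. For the lower bound we choose the kicks one at a time, and prove $\|A\|\ge(c\eta)^e\prod\|B_i\|$ by induction, where $e\le C$ is the number of effective states. The new patch is met at most once. So a product in which it has an effective state $S$ is of the form $A_+SA_-$, where $A_\pm$ involve only earlier kicks. It is enough to ensure that
\begin{equation}\label{eq:glue}
\|A_+SA_-\|\ge c\eta\,\|A_+\|\,\|A_-\|.
\end{equation}

Choose the lattice of each group much finer than those of the earlier groups. Then, as the orbit ranges over all those through the new patch, the pairs $(A_-,A_+)$ form a list of at most $C$ elements, up to arbitrarily small errors. Indeed, marking and admissibility are closed conditions, so there are at most $C$ marked times to consider. At each of them the iterate of the new patch meets at most one patch of an earlier group, and within the current group only its eight neighbours matter. The errors are negligible, since the norms of $A_\pm$ are bounded below by the induction hypothesis.

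For a given pair we have $\|A_+\Pi A_-\|=|A_+v|\,\|\Pi A_-\|$. This is at least $c\|A_+\|\|A_-\|$ unless $v$ lies in one of two short arcs of directions. Choose $v$ outside all these arcs. The set of $t\in\R$ for which $S=I+t\Pi$ violates \eqref{eq:glue} is then an interval, whose length is a small multiple of $\eta$ if the constant in \eqref{eq:glue} is small. Choose $a\in(0,\eta)$ such that $\pm a$ avoid all these intervals. This proves \eqref{eq:prod}.

\step{Step 5: ideal cocycles}
An \emph{ideal cocycle} along an orbit of $f$ is obtained by inserting $I\pm a\Pi$ in the plateaus, and $I\pm a\Pi$ or $I$ in the rest of the patches. We show that it has no nonzero bounded solution, and that a solution equal to $v$ at the time of a kick is unbounded in both time directions.

After each visit, the orbit crosses a plateau in the first group of some disc, and then a plateau in its second group. Call the time of the first of these two crossings a \emph{vertex of the first kind}. If two consecutive such vertices are more than $5\ell$ apart, or if there is no next or previous one, fill the gap with \emph{vertices of the second kind}. They are spaced by between $\ell$ and $2\ell$, and the two nearest to a vertex of the first kind are at distances exactly $\ell$ and $2\ell$ from it.

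Let $s<t<u$ be consecutive vertices, and let $A$ and $B$ be the products from $s$ to $t$ and from $t$ to $u$. We have
\begin{equation}\label{eq:angle}
\|BA\|\ge\sigma\|A\|\|B\|\quad\text{and}\quad\|A\|,\|B\|\ge4\mu^{-2}\sigma^{-1}
\end{equation}
for some $\sigma>0$, for the following reasons.
\begin{itemize}
\item If $t$ is of the first kind, the state at $t$ is effective, and \eqref{eq:prod} gives $\sigma=\mu^3$. A product starting at a vertex of the first kind has norm at least $\mu K/C$, by \eqref{eq:prod} and Step 3. This is large enough if $K$ is large.
\item A product starting or ending at a vertex of the second kind consists, by (a), of a hyperbolic stay in $V$ and of at most $CN$ other steps at its far end. Its norm tends to infinity with $\ell$. If $t$ is of the second kind, the first inequality holds with $\sigma$ independent of $\ell$. So it suffices to take $\ell$ large.
\end{itemize}

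For matrices of determinant one and any vector $w$,
\[\|BA\|\,|w|\le\|B\|\,|A^{-1}w|+\|A\|\,|Bw|.\]
To see this, take unit vectors $\xi,\zeta$ with $\omega(\zeta,BA\xi)=\|BA\|$, and expand $w$ in the basis $(B^{-1}\zeta,A\xi)$. With \eqref{eq:angle}, every solution satisfies
\begin{equation}\label{eq:three}
\max(|w_s|,|w_u|)\ge2|w_t|.
\end{equation}
So no nonzero solution is bounded.

Now let $w_s=v$, where $s$ is the time of a kick, and let $t<u$ be the next two vertices. The interval $[s,u]$ is admissible, and the first inequality of \eqref{eq:angle} holds as before. Applying \eqref{eq:prod} with the state $\Pi$ at time $s$ gives
\[|w_u|\ge\mu^2\|BA\|\ge4\|A\|\ge2|w_t|.\]
By \eqref{eq:three}, the solution keeps doubling from one vertex to the next. For the past, use the two previous vertices and the identity $\|\Pi A\|=|A^{-1}v|$.

\step{Step 6: conclusion}
After blowing up $\Sigma$, the ideal cocycles form a compact set. By Step 5 they are uniformly hyperbolic, and the directions $v$ are transverse to $E^s$ and $E^u$. Let $G$ be the composition of $f$ with all the kicks of Lemma \ref{lem:kick}, whose supports are disjoint. As $\rho\to0$, the cocycles of $G$ approach ideal ones on bounded time intervals, and the tangents to the walls approach the directions $v$. So (H) and (T) hold for small $\rho$, and the gates persist. Smoothing the kicks and the prongs gives the required approximations.
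\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gp}]
Let $T$ be large in terms of the constants in (H) and (T), which are uniform under small perturbations. A periodic point of period $n$ outside $\Sigma$ is a hyperbolic fixed point of a composition of branches, so there are finitely many of them. A perturbation localized at one point of the orbit moves this fixed point in any direction. By induction on $n$, we may assume that $\Gamma$ contains no periodic point of period at most $T$.

Cover $\Gamma$ by finitely many small balls, such that no orbit returns to the doubled ball within $T$ steps. For each ball take two Hamiltonian vector fields which are supported in the doubled ball, bounded by a constant, and equal to the coordinate fields on the ball. Composing their flows gives a family $G_t=\varphi_t\circ G$, with $t$ in a small ball of $\R^d$. We show that almost every $t$ works.

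For $n>T$, (G2) follows from (H) and (T). For $n\le T$, the parameters move the last point of an orbit segment ending on $\Gamma$ freely, without moving the previous ones. So (G2) holds for almost every $t$ by Sard's theorem.

For (G1), let $m=2T$. A segment with more than $m$ times near $\Gamma$ has three such times $n_1<n_2<n_3$ which are at least $T$ apart. Fix these times, the three walls and the branches used in between. There are at most $C^L$ choices. Let
\[\Phi(x,t)=\big(h_1(x_{n_1}),h_2(x_{n_2}),h_3(x_{n_3})\big),\qquad x=x_{n_2},\]
where $h_i$ is the signed distance to the $i$-th wall. Along an actual orbit with $|\Phi|$ small, consider three variations of $(x,t)$, all of bounded size:
\begin{itemize}
\item a unit stable vector at time $n_1$, with $t$ fixed;
\item a unit unstable vector at time $n_3$, with $t$ fixed;
\item a variation of $t$ whose vector field is a unit stable vector at $x_{n_2}$, together with the bounded solution of the variational equation given by the splitting.
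\end{itemize}
The vector field of the third variation vanishes at the other points of the orbit within $T$ steps of $n_2$. So by (H) and (T), the images of these variations under $D\Phi$ have the form
\[(c_1,o,o),\qquad(o,o,c_3),\qquad(O(1),c_2,O(1)),\]
where $|c_i|\ge c$ and $o=O(\lambda^{-2T})$. For large $T$, the map $D\Phi$ is thus onto, with a bounded right inverse.

Outside $W$, and for $L$ large in terms of $W$, the $C^2$ norm of $\Phi$ is at most $\Lambda^{CL}$, with $C$ independent of $W$. Cover the space of pairs $(x,t)$ by boxes of side $\Lambda^{-CL}$, on which $D\Phi$ is nearly constant. We find that the pairs whose orbit is within $2\sigma$ of $\Gamma$ at three such times have total volume at most $\Lambda^{CL}\sigma^3$.

If the orbit of $x$ has three such times within $\sigma$, then all points in a disc of radius $\sigma\Lambda^{-L}$ around $x$ have them within $2\sigma$. By Fubini's theorem, the bad parameters $t$ have measure at most $\Lambda^{C'L}\sigma$. Take $\sigma=\Lambda^{-(C'+1)L}$, and apply the Borel--Cantelli lemma for a countable basis of neighbourhoods $W$.
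\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shadow}]
\step{Step 1: continua}
Let $T$ be large and $x\notin\Sigma$. The orbit of $x$ meets $\Gamma$ at most $m$ times. So a small neighbourhood of $x$ is covered by closed sets, in number bounded independently of $T$, on each of which $G^T$ and $G^{-T}$ are fixed compositions of branches. By (H), two points of the same set satisfy
\[\dist(y,y')\le C\lambda^{-2T}\big(\dist(G^Ty,G^Ty')+\dist(G^{-T}y,G^{-T}y')\big).\]
The same is true near a point of $\Sigma$, using the sectors. The diameter of a continuum is at most the sum of the diameters of finitely many closed sets covering it. Hence there are $T$ and $c_0\in(0,\eps)$ such that every continuum $B$ of diameter at most $c_0$ satisfies
\begin{equation}\label{eq:cw}
\max\big(\diam G^T(B),\diam G^{-T}(B)\big)\ge4\diam B.
\end{equation}
Let $\gamma_0=c_0\Lambda^{-2T}/2$. We say that a continuum $B$ is \emph{$(\gamma,j)$-unstable} for $g$ if $\diam B=\gamma$ and $\diam g^{-iT}(B)\le\gamma$ for $1\le i\le j$. Stable continua are defined symmetrically.

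\step{Step 2: cores}
We claim that each gate has constants $\gamma\le\gamma_0$, $n$, $j$ and $r\le\gamma$ with the following property, for all $g$ that are $C^0$-close to $G$.

\smallskip
$(*)$ Let $p$ be a point of the gate. Let $B$ be $(\gamma,j)$-unstable and within $r$ of $p$, and let $A$ be $(\gamma,j)$-stable and within $r$ of $G^n(p)$. Then some $z\in B$ satisfies $g^n(z)\in A$ and $\dist(g^i(z),G^i(p))<\eps$ for $0\le i\le n$.

\smallskip
Fix $\gamma$ small, and let $j\to\infty$, $r\to0$ and $g\to G$. Any Hausdorff limit of the continua $B$ contains $p$, has diameter $\gamma$, and has small backward iterates. So it lies in the unstable separatrices of $p$, and it contains an initial segment of one of them of diameter at least $\gamma/2$.

After a number $n'$ of iterates depending only on $\gamma$, this segment covers the local separatrix in the definition of the gate. Hence $g^{n'}(B)$ contains a subcontinuum running along any prescribed arc of that separatrix, as closely as we wish. The same holds for $g^{-n'}(A)$ and a stable separatrix. The crossing in the definition of the gate now gives $(*)$, where $n$ is $2n'$ plus the integer in that definition.

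The core of the gate is a neighbourhood so small that each of its points follows the orbit of some point $p$ of the gate within $r/4$, during $n$ iterates of $G$.

\step{Step 3: growth}
Fix a finite family of gates. Let $j$ be the largest of their constants $j$, and $r_0$ the smallest of their constants $r$. For $g$ close to $G$, inequality \eqref{eq:cw} holds with the factor $2$, for diameters between $r_0$ and $c_0$. We claim that there is $n_*$ with the following property.

\smallskip
$(**)$ Let $\gamma,\gamma'$ be constants of gates of the family. Let $B$ be a closed ball of radius $r_0/4$ or a $(\gamma,j)$-unstable continuum, let $z\in B$, and let $n\ge n_*$. Then there is a continuum $B'$ with $z\in B'\subset B$, such that $g^n(B')$ is $(\gamma',j)$-unstable and $\diam g^i(B')\le c_0$ for $0\le i\le n$. The same holds for $g^{-1}$.

\smallskip
First, some iterate of $B$ of bounded order has diameter greater than $c_0$. For an unstable continuum, the diameter doubles every $T$ steps until this happens. For a ball, if this never happened under $G$, then \eqref{eq:cw} would force the diameters to tend to zero, although the area is constant. Compactness bounds the time, and the bound passes to $g$.

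Next, take a continuous increasing family of continua from $\{z\}$ to $B$; it exists by \cite[Theorem 1.8]{Na}. Let $B'$ be the last one such that the numbers $d_i=\diam g^i(B')$ satisfy $d_n\le\gamma'$ and $d_i\le c_0$ for $0\le i\le n$. By the above, $B'\ne B$. Along the times congruent to $n$ modulo $T$, the sequence $(d_i)$ has no interior maximum larger than $\gamma_0$. So $d_i\le\Lambda^{2T}\gamma_0<c_0$ for all $i$, and therefore $d_n=\gamma'$.

Finally, if $d_{n-iT}>\gamma'$ for some smallest $i\le j$, the diameters keep doubling backwards from that time. They would exceed $c_0$ if $n_*$ is large. This proves $(**)$.

\step{Step 4: gluing}
Assume that the maximal invariant set of $g$ in $M\setminus\Of$ is hyperbolic. Consider a segment of $\delta$-pseudo orbit which avoids $\Of$, except perhaps for its first $n_*+1$ terms and its last one. If $\delta$ is small, all but boundedly many terms at its two ends lie near this hyperbolic set. By the shadowing lemma, the segment is then $r_0/4$-shadowed. This is uniform in a $C^1$-neighbourhood of $g$.

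Let $(x_i)_{0\le i\le L}$ be a $\delta$-pseudo orbit, extended on both sides by true orbits. Let $t_1$ be the first time $t\ge0$ such that $x_t\in\Of$ or $t\ge L$. If $t_l<L$, then $x_{t_l}$ lies in the core of a gate, whose constants we denote by $\gamma_l,n_l,r_l$. Let $t_{l+1}$ be the first time $t\ge t_l+n_l+n_*$ such that $x_t\in\Of$ or $t\ge L$.

During $[t_l,t_l+n_l]$ the pseudo orbit follows the gate within $r_l/2$, if $\delta$ is small. During $[t_l+n_l,t_{l+1}]$ it is $r_0/4$-shadowed by a true orbit $(y_i)$. The same is true during $[-n_*,t_1]$.

We construct $(\gamma_l,j)$-unstable continua $B_l$ which come within $r_0/2$ of $x_{t_l}$, and all of whose points have pasts that $4\eps$-shadow $(x_i)_{0\le i\le t_l}$. At the last time we use any of the constants $\gamma$. For $B_1$, apply $(**)$ to the ball centred at $y_{-n_*}$.

Given $B_l$, apply $(**)$ for $g^{-1}$ to the ball centred at $y_{t_{l+1}}$. This gives a $(\gamma_l,j)$-stable continuum $A$ containing $y_{t_l+n_l}$. Its points follow $(y_i)$ within $c_0$, and end within $r_0/4$ of $y_{t_{l+1}}$. By $(*)$, some $z\in B_l$ follows the gate within $\eps$ and lands in $A$. Apply $(**)$ to $B_l$ and $z$, with $n=t_{l+1}-t_l$, and let $B_{l+1}=g^n(B')$. All points of $B'$ follow $z$ within $c_0$, so $B_{l+1}$ has the required properties.

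The last continuum provides an orbit which $4\eps$-shadows the pseudo orbit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gates}]
By symmetry we only treat unstable curves. Call a set \emph{free} if none of its forward iterates meets $W$. Only free curves need to be considered.

\step{Step 1: reaching a saddle}
Fix $T$ as in Lemma \ref{lem:cut}. We claim that there are $c>0$ and a finite set $\Qf$ of saddles with clean orbits, with the following property. Each free unstable curve of length $\ell\le r_T$ contains a point, at distance at least $c\ell$ from its ends, whose forward orbit stays at distance at least $c\ell$ from $\Gamma$ and converges to the orbit of a point of $\Qf$.

Apply Lemma \ref{lem:cut} repeatedly, shortening the curve to length $r_T$ whenever it gets longer. The nested arcs have a common point, whose orbit eventually stays at distance at least $\beta=c_Tr_T$ from $\Gamma$. At large multiples of $T$, the current curve extends by $\beta$ on both sides of this orbit. By the Anosov closing lemma, the orbit comes at such times arbitrarily close to periodic orbits which stay $\beta/2$ away from $\Gamma$ and a fixed distance away from $\Sigma$. These lie in a compact hyperbolic set, so their local stable manifolds have uniform size. Let $\Qf$ be a sufficiently dense finite set of these periodic points. The local stable manifold of one of them crosses the current curve, which proves the claim.

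For a curve $\alpha$, write $\alpha\to q$ if an interior point of $\alpha$ has a clean forward orbit converging to the orbit of $q$. Write $q\to q'$ if a clean orbit goes from the orbit of $q$ to that of $q'$. These connections are transverse by (H), so the relation is transitive by the inclination lemma. If $\alpha\to q$, the iterates of $\alpha$ accumulate on all of $W^u(q)$, which is therefore free if $\alpha$ is.

As $\Qf$ is finite, each free curve leads to some $q\in\Qf$ such that $W^u(q)$ is free, and $q\to q'$ implies $q'\to q$ for all $q'\in\Qf$. It remains to find a gate to which such a point $q$ leads.

\step{Step 2: $W^u(q)$ has a fold}
The one-sided tangents to $W^u(q)$ lie in $\Ef^u$, so they are transverse to the walls. Hence a compact arc of $W^u(q)$ is piecewise smooth, and only finitely many of its points have a past meeting $\Gamma$. A \emph{fold} is a point of $W^u(q)$ whose two half-tangents, pointing away from it, are $\theta$-close to the same vector of $\Ef^u$. Suppose that there is no fold.

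There is $T_0$ with the following property. If the $T_0$ preceding iterates of $y\in W^u(q)$ are at distance at least $d$ from $\Gamma$, then all tangent lines to $W^u(q)$ near $y$ are close to a single direction of $\Ef^u$. As there is no fold, $y$ is then the midpoint of an unstable curve in $W^u(q)$, whose length depends only on $d$.

Let $Y$ be the closure of the unstable set of the orbit of $q$. It avoids $W$, so $Y\ne M$. Let $T'$ be large, let $z$ be very close to $Y$, and take $y$ in that unstable set with $\dist(z,y)\le2\dist(z,Y)$. By (G1) there is $d>0$, depending on $T'$, such that the orbit of $y$ is within $d$ of $\Gamma$ at no more than $m$ times in $[-T_0,T']$. Discard these times and the $T_0$ times following each of them. At most $m+1$ intervals of $[0,T']$ remain.

At the start of such an interval, slide $y$ along its unstable curve until $z-y$ is a stable vector. During the interval, of length $n$ say, the distance from $z$ to $y$ is then multiplied by at most $C\lambda^{-2n}$. At a discarded time it is multiplied by at most $\Lambda$. The number of discarded times does not depend on $T'$. So for large $T'$,
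\[\dist(G^{T'}(z),Y)\le\tfrac12\dist(z,Y)\]
for all $z$ near $Y$. Since area is preserved, the open set $\{\delta/2<\dist(\cdot,Y)<\delta\}$ must then be empty for small $\delta$. This contradicts the connectedness of $M$.

\step{Step 3: a fold produces a gate}
Under iteration, no wall direction separates the two half-tangents at a fold. So they follow the same branches, and the angle between them tends to zero. We obtain two smooth unstable curves $\alpha_1,\alpha_2\subset W^u(q)$ issuing from the same point, with the same arbitrarily small length $\ell$, and making an arbitrarily small angle. Their other points have clean pasts.

Let $y_1\in\alpha_1$ be given by Step 1, converging to the orbit of $q'\in\Qf$. It has a local stable manifold of size at least $c'\ell$, made of points with clean futures, where $c'$ does not depend on the angle. This manifold meets $\alpha_2$ at a point $y_2\ne y_1$. For small $\ell$, the orbits of $y_1$ and $y_2$ are two clean connections from $q$ to $q'$ which stay $\eps/4$-close at all times.

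There is also a clean connection from $q'$ to $q$. Concatenating loops through $y_1$ or $y_2$ gives a horseshoe with two symbols for some iterate of $G$. It is homoclinically related to $q$ by clean orbits, and any two of its points stay $\eps/2$-close under $G$ for all time.

All but finitely many periodic points of a horseshoe are accumulated by it along each of their four separatrices \cite{NP}. Let $p$ be such a point. As the horseshoe is mixing, for all large $n$ it contains transverse connections of length $n$ from each local unstable separatrix to each local stable separatrix. So the orbit of $p$ is a gate, and $q\to p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slide}]
\step{Step 1: gaps}
We claim that for every $\kappa>0$ the following holds, for $F=\varphi\circ G$ with $\varphi$ small enough in terms of $\kappa$, and for all small $s$, uniformly in $\varphi$. Every unstable curve of length $s$ contains a point $y$ such that each sequence $(z_n)_{n\ge0}$ with
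\begin{equation}\label{eq:gap}
\dist(z_0,y)\le s^{1+\kappa},\qquad\dist(z_{n+1},F(z_n))\le s^{1+\kappa}\lambda^n
\end{equation}
meets $\Of$. We call $y$ a \emph{forward gap point}. Similarly, every arc of length $s$ in a wall contains a \emph{backward gap point}, which has the same property for $F^{-1}$.

Take $T$ large and apply Lemma \ref{lem:cut} repeatedly. We get curves $\alpha_i$ of lengths $\ell_i\ge s\lambda^{iT}$. We stop when one of the next $T$ iterates meets $W$, or when $\ell_i>r_T$. In the first case, let $y$ be the preimage of any point of the last curve. In the second case, the hypothesis and the compactness of the set of unstable curves of length at least $r_T$ give a point of the last curve which enters $\Of$ in bounded time and to a definite depth. This persists for small $\varphi$, and we let $y$ be the preimage of this point.

Let $e_i=\dist(z_{iT},F^{iT}(y))$. As long as $e_i/\ell_i$ is small, both points follow the same smooth branches during the next $T$ steps. Lemma \ref{lem:cut} and \eqref{eq:gap} then give
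\[e_{i+1}/\ell_{i+1}\le C\,e_i/\ell_i+C_Ts^\kappa,\]
where $C$ does not depend on $T$. There are at most $\log(1/s)/(T\log\lambda)$ stages. So for large $T$ we have $e_i/\ell_i\le C_Ts^{\kappa/2}$ throughout, and $(z_n)$ follows the orbit of $y$ into $\Of$.

For an arc in a wall, (T) gives $T_0$ such that $T_0$ backward steps bring its tangent vectors close to $E^s$. By (G2), which is an open condition for $n\le T_0$, the arc is cut into boundedly many parts during these steps. So a subarc of length $cs$ is sent to a stable curve, unless it meets $W$ on the way. We conclude by the stable version of the claim, with $\kappa/2$.

\step{Step 2: scales and successors}
The perturbation is made in $J=km$ rounds, giving maps $G_0=G$ and $G_j=\psi_j\circ G_{j-1}$. Let $s_1$ be very small, and set
\[s_{j+1}=s_j^{10},\qquad L_j=\lfloor\theta_1\log(1/s_j)\rfloor,\qquad N_j=\lfloor\theta_2L_j\rfloor.\]
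The constants $\theta_1,\theta_2>0$ depend only on $G$, and are so small that
\begin{equation}\label{eq:scales}
\Lambda^{(C_0+2)(L_1+\dots+L_J)}\le s_1^{-1/100},\qquad\Lambda^{N_j}\le\lambda^{L_j/4},\qquad N_j\le L_j/4.
\end{equation}
The map $\psi_j$ will have $C^1$ size at most $\eta_j$, and round $j$ uses Step 1 for $G_{j-1}$ with an exponent $\kappa_j$. These numbers are chosen backwards, before $s_1$. We take $\eta_J$ as small as desired, then $\kappa_J\ll\theta_1\theta_2\eta_J$, then $\eta_{J-1}$ so small that Step 1 applies with $\kappa_J$, and so on, with $\eta_1\le\dots\le\eta_J$.

In round $j$, a \emph{successor} of a point $x\in\Gamma_i$ is a point $x'\in\Gamma_{i'}$ such that
\[\dist(G_{j-1}^n(x),x')\le s_j^{1/4},\]
where either $1\le n\le L_j$, or $n=0$ and $i'>i$. In Step 3 we construct $\psi_j$, with $C^0$ size at most $s_j^{0.9}$ and $C^2$ norm at most $s_j^{-2}$, such that:

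\smallskip
$(R_j)$ If $x\in\Gamma_i$ has no successor in round $j$, then every $s_j^2$-pseudo orbit of $G_j$ passing within $s_j^2$ of $x$ meets $\Of$.

\smallskip
Let us first deduce the lemma. Suppose that an orbit $(z_n)$ of $G_J$ avoids $\Of$ and contains a point $x_J\in\Gamma$. For each $j$, it is an $s_j^2$-pseudo orbit of $G_j$. If it passes within $s_j^2$ of a wall point $x_j$, then by $(R_j)$ this point has a successor $x_{j-1}$ in round $j$. By \eqref{eq:scales}, the orbit passes within $2s_j^{1/4}$ of $x_{j-1}$ at most $L_j$ steps later. For $j\ge2$ this distance is at most $s_{j-1}^2$, so the argument can be repeated.

We get $J+1$ wall points, at most $k$ of which occur at the same time. So $(z_n)$ is within $2s_1^{1/4}$ of $\Gamma$ at more than $m$ times, in an interval of length $L=L_1+\dots+L_J$. By \eqref{eq:scales}, the nearby orbit of $G$ avoids $W$ and is within $\Lambda^{-C_0L}$ of $\Gamma$ at these times. This contradicts (G1).

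\step{Step 3: one round}
We drop the index $j$, and write $F=G_{j-1}$ and $\tau=s^{2\kappa}$. Outside $W$, the branches of $F$ have $C^2$ norm at most $s^{-1/4}$. Using Step 1, cut each wall, slightly prolonged, at backward gap points into segments of length between $s$ and $3s$.

By \eqref{eq:scales}, if $F^n(I)$ meets $W$ for a segment $I$ and some $n\le L$, then $(R_j)$ will hold automatically for the points of $I$. We say that $I$ is \emph{treated} if this does not happen and $I$ contains a point with no successor. The arcs $I_n=F^n(I)$, $1\le n\le L$, of a treated segment stay at distance at least $s^{1/4}/2$ from $\Gamma$. For $n\le N$, the map $F^n$ is smooth on $I$, and in a Darboux chart it is affine on $I$ up to an error $s^{1.6}$.

For $1\le n\le N$, take coordinates $(u,v)$, obtained from a Darboux chart by a similarity, in which the chord of $I_n$ is $[0,1]\times\{0\}$. Since $N$ is large, $I_N$ is an unstable curve much longer than $s$. By Step 1, applied to a subarc of length $|I_N|/4$, it contains a forward gap point $y$ with abscissa $u_*\in[\frac14,\frac34]$. Consider the Hamiltonian
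\[H(u,v)=v\,\zeta(u)\,u(1-u)(u_*-u)\,\chi\Big(\frac{v}{u(1-u)}\Big).\]
Here $\chi$ equals $1$ near $0$ and is supported in $[-\frac12,\frac12]$. The function $\zeta$ equals $1$ on $[\tau,1-\tau]$, is supported in $[\tau/2,1-\tau/2]$, and has $i$-th derivative $O(\tau^{-i})$.

Then $D^2H$ is bounded and $D^3H=O(1/\tau)$. The flow preserves the axis $v=0$, where it reads $\dot u=u(1-u)(u_*-u)$ on $[\tau,1-\tau]$. So in time $C\log(1/\tau)$ it brings this whole interval within $\tau$ of $u_*$.

Let $\psi$ be the time-$c\eta$ map of this flow around $I_n$, for all treated segments $I$ and all $1\le n\le N$. These maps have disjoint supports. Indeed, suppose that $I_n$ and $I'_{n'}$ are within $s^{0.8}$ of each other. If $n>n'$, then $I_{n-n'}$ is within $s^{1/2}$ of $\Gamma$, which is excluded. If $n=n'$, then $I$ and $I'$ are within $s^{1/2}$ of each other. They lie on the same wall, since otherwise all the points of one of them would have a successor. Then $I_n$ and $I'_n$ are distinct subarcs of a nearly straight curve, and the supports are disjoint because $\zeta$ vanishes near $0$ and $1$.

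So $\psi$ has $C^1$ size at most $\eta$, $C^0$ size at most $Cs\Lambda^N\le s^{0.9}$, and $C^2$ norm at most $s^{-2}$. By the choice of $\kappa$, the total flow time $c\eta N$ exceeds $C\log(1/\tau)$.

Let $(z_n)$ be an $s^2$-pseudo orbit of $\psi\circ F$, with $z_0$ within $s^2$ of a point $x$ of a treated segment $I$. For $|n|\le L$ it stays within $s^{0.8}$ of $F^n(x)$. The argument just given shows three things.
\begin{itemize}
\item For $1\le n\le N$, it can meet only the supports around the image at time $n$ of the wall containing $I$.
\item For $N<n\le N+L/2$, it meets no support. Otherwise an iterate of $I$ of order between $1$ and $L$ would be within $s^{1/2}$ of $\Gamma$.
\item For $-L/2\le n\le0$, it meets no support. Otherwise an iterate of a treated segment, of order between $1$ and $L$, would be within $s^{1/2}$ of $x$.
\end{itemize}
Viewed as a pseudo orbit of $F$, it thus has jumps at most $s^2$ in the last two time ranges. Beyond them its jumps are at most $Cs\Lambda^N$. By \eqref{eq:scales} and the choice of $\kappa$, this is much smaller than $s^{1+\kappa}\lambda^{L/2}$. So the condition on the jumps in \eqref{eq:gap} holds forwards from time $N$, and backwards from time $0$.

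Let $u\in[0,1]$ be the parameter of $x$ in $I$.
\begin{itemize}
\item If $u<2\tau$ or $u>1-2\tau$, then $z_0$ is within $s^{1+\kappa}$ of an end of $I$, which is a backward gap point. So the past of $(z_n)$ meets $\Of$.
\item Otherwise $z_n$ follows the flow on the axis for $1\le n\le N$, up to an accumulated error $(2\Lambda)^NCs^{1.6}\le s^{1.5}$. So $z_N$ is within $C\tau|I_N|+s^{1.5}\le(|I_N|/4)^{1+\kappa}$ of $y$, and the future of $(z_n)$ meets $\Of$.
\end{itemize}
This proves $(R_j)$, and the lemma.
\end{proof}

\section{Remarks}

We end with a few comments on the statement and the proof.
\begin{itemize}
\item The theorem cannot be extended to dimension three or more, by \cite{BLW}. Nor can ``generic'' be replaced by ``open and dense'', by \cite{B}.
\item It also fails in the $C^r$ topology for large $r$. Shadowing implies transitivity for conservative maps, whereas the KAM theorem gives open sets of maps with periodic discs. The perturbations of Lemmas \ref{lem:approx} and \ref{lem:slide} have unbounded second derivatives.
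\item The proof shows that, for an open and dense set of $f\in\Df$, the orbits which avoid small neighbourhoods of finitely many hyperbolic periodic orbits or former elliptic orbits form a uniformly hyperbolic set. The map itself need not be hyperbolic: its elliptic orbits all pass through these neighbourhoods.
\item We obtain no estimate of $\delta$ in terms of $\eps$. We have not treated periodic shadowing, surfaces with boundary, or the case of three-dimensional flows raised in \cite{BLW}.
\end{itemize}

\end{document}
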